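\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\bbR{{\mathbb R}}
\DeclareMathOperator{\dist}{dist}

\begin{document}


\title[]{A uniform additive energy bound for convex surfaces in $\bbR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $N$ points in convex position in $\bbR^3$ have additive energy at most $N^{2+o(1)}$, a discrete Stein--Tomas estimate which is uniform over all strictly convex surfaces.
\end{abstract}

\maketitle

The additive energy $E(A)$ of a finite set $A\subset\bbR^3$ is the number of solutions in $A$ of $a+b=a'+b'$. It is the mean value of $|\sum_{a\in A}e^{2\pi i a\cdot y}|^4$, so the discrete counterpart of the endpoint Stein--Tomas theorem for a surface $\Gamma$ is the estimate
\begin{equation}\label{diag}
E(A)\le C_\epsilon\,|A|^{2+\epsilon}
\end{equation}
for all finite $A\subset\Gamma$. Bourgain and Demeter \cite{BD} deduced \eqref{diag} for the paraboloid from a theorem of Pach and Sharir \cite{PS}, and they asked about the sphere. Jing and Wu \cite{JW} recently answered this by proving \eqref{diag} for every irreducible algebraic surface containing no line, with a constant depending on the degree. For compact $C^2$ surfaces of positive curvature, decoupling \cite{BD} gives \eqref{diag} when the points of $A$ are separated by a fixed negative power of $|A|$. These results leave open the case of a general strictly convex surface, which need not be algebraic or smooth and whose curvature may vanish. In the plane, Cushman, Demeter, and Wu \cite{CDW} have shown that strict convexity alone implies the corresponding sixth moment estimate. Convexity is also enough in three dimensions:

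\medskip
\noindent{\bf Theorem.} {\sl There is an absolute constant $C$ such that every set $A$ of $N\ge3$ points in convex position in $\bbR^3$ satisfies
\begin{equation}\label{main}
E(A)\le N^2\exp\big(C\sqrt{\log N\,\log\log N}\,\big).
\end{equation}
In particular, \eqref{diag} holds on the boundary of every strictly convex body in $\bbR^3$, with $C_\epsilon$ depending only on $\epsilon$.}

\medskip
\noindent(A finite set is in convex position if each of its points is a vertex of its convex hull.)

\medskip
\noindent{\bf Comments:}

\noindent(a) The exponent $2$ is sharp because of the trivial solutions. Some unbounded factor is needed as well, since subsets of the paraboloid can have energy of order $N^2\log N$ (see \cite{JW}). We do not determine the best factor. For the sphere, the exponent known before \cite{JW} was Mudgal's $2+2/9$ \cite{Mu}. The method of \cite{JW} is extended to varieties of higher dimension in \cite{H}. Those two papers rely on polynomial partitioning and B\'ezout's theorem, and their constants depend on the degree.

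\noindent(b) For arbitrary coefficients $c_a$ the theorem gives the discrete restriction estimate
\begin{equation*}
\lim_{r\to\infty}\Big(\frac1{r^3}\int_{[0,r]^3}\Big|\sum_{a\in A}c_ae^{2\pi ia\cdot y}\Big|^4dy\Big)^{1/4}\le N^{o(1)}\Big(\sum_{a\in A}|c_a|^2\Big)^{1/2}.
\end{equation*}
Indeed, if $\sum|c_a|^2=1$, the terms with $|c_a|\le1/N$ contribute at most $1$. The others fall into $O(\log N)$ classes on which $|c_a|$ is constant up to a factor of $2$, and \eqref{main} applies to each class.

\noindent(c) By the Cauchy--Schwarz inequality, $|A\pm A|\ge N^{2-o(1)}$. Hence a subset in convex position of any finite $X\subset\bbR^3$ has at most $|X+X|^{1/2+o(1)}$ points. For $X=\{1,\dots,n\}^3$ this is, up to the $o(1)$, Andrews's bound $Cn^{3/2}$ for the number of vertices of a lattice polytope \cite{A}. Here no lattice structure is needed.

\noindent(d) The proof shares some features with Oberlin's argument in \cite{O}. There an $L^4$ estimate, uniform in the surface, is obtained by studying differences of points of the surface. The geometry enters through the gradient map and a multiplicity hypothesis, and an inequality valid for only one ordering of a pair is completed by symmetry. We too work with differences and in the gradient plane, but we have to prove our multiplicity bound. It says that, away from some exceptional pairs, the solutions of $a+b=\sigma$ cross a line of suitable direction in the gradient plane at most once (see \eqref{mono}). The exceptional pairs are controlled by a one-sided inequality and a symmetry.

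\noindent(e) The two applications of the Cauchy--Schwarz inequality at the end of the proof, and the resulting recursion, follow \cite{JW}. The use of order in place of curvature is in the spirit of \cite{CDW}. The boxes below are those of Bentley's range trees \cite{B}, a similar dyadic splitting of a graph appears in \cite{BCSTT}, and our cells play the role of Matou\v{s}ek's partitions with small crossing number \cite{Ma}. No theorem from these papers is used.

\begin{proof}
Throughout, $C$ denotes an absolute constant and $X\lessapprox Y$ abbreviates $X\le C(\log N)^CY$. Points of $\bbR^3$ are written $a=(x(a),z(a))$ with $x=(x_1,x_2)$.

Each $a\in A$ is the unique minimizer on $A$ of some linear functional, and we may take the coefficient of $z$ in this functional to be nonzero. Divide $A$ in two according to the sign of that coefficient. Since $E^{1/4}$ is an $L^4$ norm and is unchanged by reflections, it is enough to treat sets $A$ for which there are vectors $p(a)=(p_1(a),p_2(a))$ with
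\begin{equation}\label{convex}
z(b)-z(a)>p(a)\cdot\big(x(b)-x(a)\big)\qquad(a,b\in A,\ a\ne b).
\end{equation}
(Thus $p$ acts as the gradient of a convex function whose graph contains $A$.) Summing \eqref{convex} around cycles of length two and three gives
\begin{equation}\label{two}
\big(p(b)-p(a)\big)\cdot\big(x(b)-x(a)\big)>0\qquad(a\neq b)
\end{equation}
and
\begin{multline}\label{three}
\big(p(c)-p(a)\big)\cdot\big(x(b)-x(a)\big)\le\\
\big(p(b)-p(a)\big)\cdot\big(x(b)-x(a)\big)+\big(p(c)-p(a)\big)\cdot\big(x(c)-x(a)\big).
\end{multline}
These inequalities persist if $x$ is replaced by $Mx$ and $p$ by $(M^{-1})^Tp$ for an invertible matrix $M$. By \eqref{two} and a rotation, we may assume that $x_1$ and $p_2$ are injective on $A$. For a two-element set $e=\{a,b\}\subset A$ with $x_1(a)<x_1(b)$, write
\begin{equation*}
x(b)-x(a)=u_e\,(1,\xi_e),\qquad p(b)-p(a)=w_e\,(-\zeta_e,1).
\end{equation*}
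Then $u_e>0$ and, by \eqref{two}, $w_e(\xi_e-\zeta_e)>0$. Let $K_e$ be the closed interval with endpoints $\xi_e$ and $\zeta_e$, and let $\delta_e>0$ be its length. For $t\in\bbR$ put $\alpha_t=p_1+tp_2$, so that
\begin{equation}\label{alpha}
\alpha_t(b)-\alpha_t(a)=w_e\,(t-\zeta_e).
\end{equation}
The reflection $x_2\mapsto-x_2$, the shear $x_2\mapsto x_2-sx_1$, and the interchange of $x_1$ and $x_2$ act on the numbers $\xi_e,\zeta_e$ by $t\mapsto-t$, $t\mapsto t-s$, and $t\mapsto1/t$.

The theorem will follow from a covering statement. For $\sigma\in\bbR^3$ let
\begin{equation*}
S_\sigma=\{(a,b)\in A^2:\ a+b=\sigma,\ p_2(a)<p_2(b)\},
\end{equation*}
and call $\zeta_{\{a,b\}}$ the \emph{slope} of $(a,b)$. A \emph{cell} is a pair $(R,J)$ with $R$ a nonempty subset of $A$ and $J$ an interval. Its \emph{size} is $|R|$. A vector $v=(v_1,v_2,v_3)$ \emph{occurs} in the cell if $v$ is a nonzero element of $R-R$ and $v_2/v_1\in J$.

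\medskip
\noindent{\bf (I)} {\sl For $1\le D\le N$ there is a family of cells with these properties.
\begin{itemize}
\item[(I.1)] The sizes of the cells add up to $\lessapprox N$.
\item[(I.2)] For each $v$, the cells in which $v$ occurs have size at most $N/D$, and their sizes add up to $\lessapprox N/D$.
\item[(I.3)] Every $S_\sigma$ is a disjoint union of $\lessapprox D$ parts. For each part there are cells $(R,J)$ and $(R',J')$ such that all its members $(a,b)$ have $a\in R$, $b\in R'$, and slope in $J\cap J'$.
\end{itemize}}

\medskip
Say that $B\subset A$ is \emph{free over} an interval $I$ if no $e\subset B$ has $K_e\subset I$. (On the paraboloid $\delta_e\ge2$, so every set is free over every shorter interval. In general $\delta_e$ can be arbitrarily small, and this is the main difficulty.) Fix a bounded open interval $I_0$ containing every $K_e$. We will obtain (I) from the following decomposition.

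\medskip
\noindent{\bf (II)} {\sl There is a finite family of pairs $(I,B)$, with $B$ free over $I$, such that the sets $B\times I$ cover $A\times I_0$ and $\sum|B|\lessapprox N$. The family is a union of $\lessapprox1$ layers, in each of which the intervals are pairwise disjoint.}

\medskip
This in turn rests on a geometric inequality for graphs.

\medskip
\noindent{\bf (III)} {\sl A graph with vertex set $B\subset A$ has $\lessapprox|B|$ edges if either of these conditions holds:
\begin{itemize}
\item[(i)] $\dist(K_e,K_f)\ge100(\delta_e+\delta_f)$ whenever the distinct edges $e,f$ meet;
\item[(ii)] every edge has $K_e\subset(0,\infty)$, and whenever the distinct edges $e,f$ meet, either $100\max K_f\le\min K_e$ or $100\max K_e\le\min K_f$.
\end{itemize}}

\medskip
We begin with (III). We will discard edges a bounded number of times, reducing their number by a factor $\lessapprox1$ each time, and then show that at most $|B|$ remain. First keep only the edges with the more common sign of $\xi_e-\zeta_e$. Using the reflection in case (i) and the interchange in case (ii), we may assume that every edge has $K_e=[\zeta_e,\xi_e]$ and $w_e>0$.

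Let $h$ be a real function on $B$. List $B$ in increasing order of $h$, cut the list into two nearly equal halves, cut each half again, and so on. The ends of an edge are parted at one of $O(\log N)$ stages. Keep only the edges parted at the most popular stage. For each block cut at that stage, pick a number lying (weakly) between the values of $h$ on its two halves, and let $\rho(a)$ be the distance from $h(a)$ to the number picked for the block of $a$. Each remaining edge $\{a,b\}$ then satisfies
\begin{equation}\label{split}
|h(b)-h(a)|=\rho(a)+\rho(b).
\end{equation}
Do this for $h=x_1$, $p_2$, and $p_1$, for which the left side of \eqref{split} is $u_e$, $w_e$, and $W_e=w_e|\zeta_e|$. The choice $h=x_1$ makes the graph bipartite: one side contains the end of each edge with smaller $x_1$, and the other side contains the end with larger $x_1$. Keeping an eighth of the edges, we may assume that for each of $u,w,W$ the larger term in \eqref{split} always comes from the same side. We say that this side \emph{governs} the quantity. If two edges meet on the governing side, their values of the quantity agree to within a factor of $2$. Let $P$ be the side governing $u$ and let $Q$ be the other side. If no two edges meet in $P$, or no two meet in $Q$, there are at most $|B|$ edges. So we assume that neither happens.

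Suppose that the edges $e,f$ meet, with $K_f$ to the left of $K_e$, and let $\gamma=\zeta_e-\xi_f$ be the gap between these intervals. Apply \eqref{three} with $a$ the common vertex and $b,c$ the other ends of $e,f$. The result is
$u_ew_f(\xi_e-\zeta_f)\le u_ew_e\delta_e+u_fw_f\delta_f$. Since $\xi_e-\zeta_f=\delta_e+\gamma+\delta_f$, this reads
\begin{equation*}
\gamma\le\Big(\frac{w_e}{w_f}-1\Big)\delta_e+\Big(\frac{u_f}{u_e}-1\Big)\delta_f .
\end{equation*}
If the common vertex is in $P$, then $u_f\le2u_e$, and so
\begin{equation}\label{key}
w_f\,(\gamma-\delta_f)\le(w_e-w_f)\,\delta_e .
\end{equation}

Consider case (ii), and let $e,f$ be as in \eqref{key}. Here $\delta_f\le\xi_f\le\zeta_e/100$, so $\gamma-\delta_f\ge\zeta_e/2$. By \eqref{key}, $w_e>w_f$ and therefore $W_e>100W_f$. Thus $Q$ governs $W$. It cannot govern $w$ as well, since then two edges meeting in $Q$ would have values of $\zeta$ within a factor of $4$. So $P$ governs $w$. Let $\rho$ and $\rho'$ be the functions in \eqref{split} for $w$ and $W$, and let $b$ be the end of $e$ in $Q$. Then $0<w_e-w_f\le\rho(b)$ and $w_f\ge w_e/2$. Hence \eqref{key} gives the first of the inequalities
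\begin{equation*}
\rho(b)\,\xi_e\ge W_e/4\ge\rho'(b)/4,\qquad \rho(b)\,\zeta_e\le W_e\le2\rho'(b).
\end{equation*}
So $K_e$ meets $[\theta/4,2\theta]$, where $\theta=\rho'(b)/\rho(b)>0$ depends only on $b$. By (ii), at most one edge at $b$ has this property. We have shown that, apart from one edge for each $b\in Q$, every edge has the leftmost interval among the edges at its end in $P$. This leaves at most $|B|$ edges.

In case (i) we have $\delta_e,\delta_f\le\gamma/100$, and \eqref{key} implies
\begin{equation}\label{small}
w_f\gamma\le2w_e\delta_e,\qquad w_f\le w_e/50 .
\end{equation}
Thus $Q$ governs $w$. For an edge $e$ whose end in $P$ is $a$, define
\begin{equation*}
V_e=\big\{c\in B:\ |p_2(c)-p_2(a)|\le w_e/4,\ \ |\alpha_{\zeta_e}(c)-\alpha_{\zeta_e}(a)|\le24\,w_e\delta_e\big\}.
\end{equation*}
This set contains $a$. If $b$ is the other end of $e$ and $c\in V_e$, then $|p_2(c)-p_2(b)|\ge3w_e/4$ and $\alpha_{\zeta_e}(a)=\alpha_{\zeta_e}(b)$. So $p(c)-p(b)$ is a nonzero multiple of $(-t,1)$ with $|t-\zeta_e|\le32\delta_e$. By (i), two edges which meet in $Q$ therefore have disjoint sets $V$.

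Now let $e,f$ be as in \eqref{key}. Let $g$ be either $f$ or an edge which meets $f$ in $Q$ and has $\dist(K_f,K_g)\le\gamma$. We claim that
\begin{equation}\label{nest}
V_g\subset V_e .
\end{equation}
Note that $w_g\le2w_f$, $\delta_g\le\gamma/100$, $|\zeta_e-\zeta_f|\le2\gamma$, and $|\zeta_e-\zeta_g|\le3\gamma$. Start at the common vertex of $e$ and $f$, move along $f$, then along $g$, and then to a point $c\in V_g$. By \eqref{small}, the total change in $p_2$ is at most
$w_f+w_g+w_g/4\le w_e/4$. By \eqref{alpha} and \eqref{small}, the total change in $\alpha_{\zeta_e}$ is at most
\begin{equation*}
2\gamma w_f+3\gamma w_g+\big(24w_g\delta_g+3\gamma w_g/4\big)\le10\,w_f\gamma\le24\,w_e\delta_e .
\end{equation*}
This proves \eqref{nest}.

The argument has a mirror image. Replace $x$ by $(p_2,p_1)$ and $p$ by $(x_2,x_1)$. This preserves \eqref{three}, exchanges $u_e$ with $w_e$, and turns $K_e$ into $-K_e$. So it exchanges $P$ with $Q$ and left with right. Let $V_e^*$ be the sets which take the place of the $V_e$. Discarding edges once more, we may assume that $2^k\le|V_e|<2^{k+1}$ and $2^l\le|V^*_e|<2^{l+1}$ for all edges $e$, with fixed $k$ and $l$. Suppose that some edge $f$ meets an edge $e$ in $P$ with $K_e$ to the right of $K_f$, and meets an edge $g$ in $Q$ with $K_g$ to the left of $K_f$. If $\dist(K_f,K_g)\le\dist(K_f,K_e)$, then $V_e$ contains the disjoint sets $V_f$ and $V_g$, which is impossible. Otherwise $V_g^*$ contains the disjoint sets $V_f^*$ and $V_e^*$, which is also impossible. So every edge is either rightmost at its end in $P$ or leftmost at its end in $Q$. Again there are at most $|B|$ edges, and (III) is proved.

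\medskip
To deduce (II) we apply the following subdivision twice. Suppose we are given $B\subset A$, a bounded open interval $J$, and $m\lessapprox|B|$ \emph{marks}, each a real number attached to a point of $B$. Let $B(I)$ be the set of points of $B$ with a mark in $I$. First record the pair $(J,B\setminus B(J))$. Then, starting with $I=J$, cut each open interval $I$ which contains marks at a median $t$ of those marks. This produces intervals $I'$, $\{t\}$, $I''$. Record
\begin{equation*}
\big(I',B(I)\setminus B(I')\big),\qquad\big(\{t\},B(I)\big),\qquad\big(I'',B(I)\setminus B(I'')\big),
\end{equation*}
and repeat with $I'$ and $I''$. There are $O(\log N)$ generations. In each of them the intervals are disjoint and the sets have total size at most $|B|+3m$. The recorded pairs cover $B\times J$: given $(a,t)$, follow the intervals containing $t$ until one is a point or contains no mark of $a$. In every recorded pair $(I,B')$, either $I$ is a point, or $I$ is open and contains no mark of a point of $B'$. Every set is free over a point, so only the second kind of pair needs attention.

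Go through the two-element subsets $e$ of $A$ in order of nondecreasing $\delta_e$, keeping $e$ as an edge whenever this does not violate (i). For each edge $f$ attach the mark $\zeta_f$ to both of its ends. By (III) there are $\lessapprox N$ marks. Every $e$ meets, or equals, an edge $f$ with $\delta_f\le\delta_e$ and $\dist(K_e,K_f)\le200\delta_e$. So some point of $e$ has a mark within $201\delta_e$ of $K_e$. Apply the subdivision to $A$ and $I_0$. If $((s,s'),B)$ is a recorded pair, then
\begin{equation}\label{near}
\dist(K_e,\{s,s'\})\le201\,\delta_e\qquad\text{whenever $e\subset B$ and $K_e\subset(s,s')$.}
\end{equation}

Cut $(s,s')$ into its midpoint and two open halves. By reflection it is enough to treat the left half $J$, and by shearing we may assume $s=0$. Consider the sets $e\subset B$ with $K_e\subset J$. By \eqref{near}, the ratio $\max K_e/\min K_e$ is at least $q=202/201$. Go through these sets in order of nondecreasing ratio, keeping $e$ as an edge whenever this does not violate (ii). For each edge $f$ and each endpoint $\kappa$ of $K_f$, attach the new marks $q^j\kappa$, $|j|\le1000$, to both ends of $f$. By (III) there are $\lessapprox|B|$ new marks.

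Each $e$ under consideration meets, or equals, an edge $f$ such that, on a logarithmic scale, $K_f$ is no longer than $K_e$ and lies within $\log100$ of it. So $K_e$ meets $[\kappa/100,100\kappa]$ for an endpoint $\kappa$ of $K_f$. Since $K_e$ has ratio at least $q$ and $q^{999}>100$, it contains a new mark of a point of $e$. Consequently, if we apply the subdivision to $B$ and $J$ with the new marks, every recorded set is free over its interval.

These pairs, together with the earlier pairs whose intervals are points (midpoints included), form the family in (II). Two pairs belong to the same layer if they come from the same generations of the two subdivisions. The pairs which were not subdivided again are counted in the first generation of the second subdivision.

\medskip
Next we prove (I). Let $T$ be the finite set of all the numbers $\zeta_e$. In the family from (II), replace each $I$ by the convex hull of $I\cap T$, and drop the pairs in which $I$ or $B$ is empty. The intervals are now compact, and the family covers $A\times T$.

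Fix a layer and order its members by their intervals. Working from the left, group them into consecutive blocks. A block is either a single member with $|B|>N/D$ (a \emph{large} block) or a maximal run of members with $\sum|B|\le N/D$ (a \emph{small} block). Two consecutive blocks have total size more than $N/D$, so there are $\lessapprox D$ blocks. A small block gives one cell, consisting of the union of its sets and the convex hull of its intervals.

Let $(I,B)$ be a large block, with $I=[t_0,t_1]$. Rank the points of $B$ once by $\alpha_{t_0}$ and once by $\alpha_{t_1}$, breaking ties arbitrarily. A \emph{box} is a nonempty set consisting of the points whose two ranks lie in two given dyadic intervals of integers. Each point is in $\lessapprox1$ boxes. A \emph{cut} is a set $\{a\in B:\alpha_t(a)\le y\}$ with $t\in I$ and $y\in\bbR$. It \emph{splits} a box if it contains some but not all of its points. Choose cuts one at a time, as long as there is a cut which splits previously unsplit boxes of total size more than $N/D$. The boxes of the whole layer have total size $\lessapprox N$, so $\lessapprox D$ cuts are chosen in the layer. The cells of the block are the pairs $(R,I)$ with $R$ a box split by no chosen cut.

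Take the cells from all blocks of all layers. Then (I.1) is clear. For (I.2) we may assume that $v_1>0$. Put $t=v_2/v_1$. In each layer the intervals of different blocks are disjoint, so only one block can have cells in which $v$ occurs. If it is small, it has a single cell, of size at most $N/D$. If it is large, note that $a'-a=v$ and \eqref{convex} imply
\begin{equation*}
\alpha_t(a)<v_3/v_1<\alpha_t(a').
\end{equation*}
So the one cut $\{\alpha_t\le v_3/v_1\}$ splits every cell of the block in which $v$ occurs. Because the choice of cuts has stopped, these cells have total size at most $N/D$. This gives (I.2).

For (I.3), let $(a,b)$ and $(a',b')$ be distinct members of $S_\sigma$ with slopes $\zeta\le\zeta'$, and put $v=a'-a=b-b'$. Adding \eqref{convex} for $(a,a')$ and for $(b,b')$ gives $(p(a)-p(b))\cdot(v_1,v_2)<0$. In the same way $(p(a')-p(b'))\cdot(v_1,v_2)>0$. The vectors $p(a)-p(b)$ and $p(a')-p(b')$ are positive multiples of $(\zeta,-1)$ and $(\zeta',-1)$, so $\zeta v_1<v_2<\zeta'v_1$. Hence
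\begin{equation}\label{order}
v_1>0,\qquad\zeta<v_2/v_1<\zeta' .
\end{equation}
In particular, $S_\sigma$ is linearly ordered by slope. Suppose also that $\zeta,\zeta'\in I$ and that $a,a'$ belong to a set $B$ which is free over $I$. For $e=\{a,a'\}$ we have $\xi_e=v_2/v_1\in I$, and therefore $\zeta_e\notin I$. By \eqref{alpha}, $\alpha_t(a')-\alpha_t(a)$ is positive at $t=\xi_e$ and vanishes only at $t=\zeta_e$. Thus
\begin{equation}\label{mono}
\alpha_t(a)<\alpha_t(a')\qquad\text{for all }t\in I .
\end{equation}
Similarly, if $b,b'\in B$, then $\alpha_t(b)>\alpha_t(b')$ for all $t\in I$.

Fix a layer, and list in order of slope those $(a,b)\in S_\sigma$ for which the layer covers $(a,\zeta_{\{a,b\}})$. Break the list whenever the block changes. Within a large block, break it also whenever $a$ crosses a chosen cut. By \eqref{mono} this happens at most once for each cut, so there are $\lessapprox D$ breaks. We claim that the first entries in each resulting run are covered by $\lessapprox1$ cells whose intervals contain all the slopes of the run. This is clear in a small block. In a large block, let $a$ and $a'$ be the first entries of the first and last members of the run. Consider the points of $B$ whose ranks, in both rankings, lie between those of $a$ and $a'$ (inclusive). They form a union of $\lessapprox1$ boxes, and by \eqref{mono} they include all first entries of the run. For $t\in I$ the function $\alpha_t$ is a convex combination of $\alpha_{t_0}$ and $\alpha_{t_1}$, so on these points it takes values in $[\alpha_t(a),\alpha_t(a')]$. No chosen cut separates $a$ from $a'$, so none splits these boxes. They are therefore cells, as claimed. The same argument applies to the second entries.

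Now assign to each $(a,b)\in S_\sigma$ a layer covering $(a,\zeta_{\{a,b\}})$ and a layer covering $(b,\zeta_{\{a,b\}})$. For each of the $\lessapprox1$ possible assignments, list the corresponding members of $S_\sigma$ by slope and break the list at both sets of places. There are $\lessapprox D$ runs, and each is a union of $\lessapprox1$ parts of the kind required in (I.3). This completes the proof of (I).

\medskip
It remains to derive \eqref{main}. For $m\ge1$ let $F(m)$ be the supremum of $E(R)/|R|^2$ over nonempty sets $R$ of at most $m$ points which admit vectors $p(a)$ as in \eqref{convex}. Subsets of $A$ are among these sets, and trivially $F(m)\le m$. Each $\sigma$ has at most $2|S_\sigma|$ representations $a+b$ with $a\neq b$, so by (I.3) and the Cauchy--Schwarz inequality
\begin{equation}\label{first}
E(A)\le2N+8\sum_\sigma|S_\sigma|^2\lessapprox D\,(N^2+Z).
\end{equation}
Here $Z$ counts the ordered couples of distinct pairs $(a,b)$, $(a',b')$ lying in the same part of some $S_\sigma$. For such a couple, \eqref{order} shows that $v=a'-a=b-b'$ occurs in both cells belonging to the part. Let $r_R(v)$ be the number of representations of $v$ as a difference of elements of $R$, and let $\sum^v$ denote summation over the cells in which $v$ occurs. By the Cauchy--Schwarz inequality, (I.2), and (I.1),
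\begin{multline*}
Z\le\sum_v\Big(\sum\nolimits^vr_R(v)\Big)^2\le\sum_v\Big(\sum\nolimits^v|R|\Big)\Big(\sum\nolimits^v\frac{r_R(v)^2}{|R|}\Big)\\
\lessapprox\frac ND\sum_{(R,J):\,|R|\le N/D}\frac{E(R)}{|R|}\lessapprox\frac{N^2}{D}\,F(N/D).
\end{multline*}
With \eqref{first} this gives $E(A)\lessapprox N^2\big(D+F(N/D)\big)$. Sets with fewer than $D$ points satisfy $E(R)\le D|R|^2$, so we conclude that
\begin{equation*}
F(m)\le(\log n)^{C}\big(D+F(m/D)\big)\qquad(3\le D\le m\le n).
\end{equation*}
Iterate this from $m=n$ until the argument of $F$ is at most $D$. At most $\log n/\log D$ steps are needed, and so
\begin{equation*}
F(n)\le D\,\big(2(\log n)^C\big)^{\log n/\log D}.
\end{equation*}
For large $n$ the choice $D=\exp\sqrt{\log n\,\log\log n}$ gives \eqref{main}, and for bounded $n$ the trivial estimate suffices.
\end{proof}

\end{document}
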